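\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\rk}{rk}

\title{Natural Boundaries for $q$-Difference Equations with $|q|=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 39A13, 30B40; Secondary: 33D15}
\keywords{natural boundary, $q$-difference equation, basic hypergeometric series}

\begin{document}

\begin{abstract}
When $|q|=1$ and $q$ is not a root of unity, many particular $q$-series are
known to have a circle as natural boundary. We show that this is a general
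property of solutions of $q$-difference equations. Let $f$ be meromorphic
near $0$ and satisfy a polynomial equation
$P(z; f(q_1z), \dots, f(q_kz))=0$, in which no quotient of two multipliers is
a root of unity. If its radius of meromorphy is finite, then either the
circle of meromorphy is a natural boundary, or $f$ has only finitely many
singularities on it, all algebraic. For linear equations only the first case
occurs. No Diophantine condition is needed. We determine exactly which basic
hypergeometric series with $|q|=1$ continue past their circle of convergence.
We also show that, for such $q$, a power series solution of a linear
$q$-difference equation with algebraic data is rational or has a natural
boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An {\em algebraic $q$-difference equation} with multipliers
$q_1, \dots, q_k \in \CC^*$ is a relation
\begin{equation}\label{101}
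P\big(z; f(q_1z), \dots, f(q_kz)\big) = 0,
\end{equation}
in which $P(z; Y_1, \dots, Y_k)$ is a nonzero polynomial in the $Y_j$ with
coefficients meromorphic in $z$. The classical case is the linear equation
with a single base $q$,
\begin{equation}\label{102}
a_0(z) f(z) + a_1(z) f(qz) + \dots + a_k(z) f(q^kz) = b(z),
\end{equation}
with polynomial coefficients and $a_0 \ne 0$. If $|q| \neq 1$, then
\eqref{102} continues any solution meromorphic near $0$ to the whole plane.
If $|q|=1$ the equation relates only values on the same circle. For $q$ not a
root of unity, solutions such as
\begin{equation}\label{103}
\Theta(z) := \sum_{n=0}^\infty q^{n^2} z^n, \qquad
G(z) := \sum_{n=0}^\infty \frac{q^{n^2}}{(q;q)_n} z^n
\end{equation}
cannot be continued beyond a disk. Here
$(a;q)_n := \prod_{j=0}^{n-1}(1-aq^j)$.

For first order linear equations there is a simple explanation. The identity
$\Theta(z) = 1 + qz\Theta(q^2z)$ shows that the singular points of $\Theta$ on
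the unit circle form a closed set invariant under an irrational rotation, so
this set is empty or is the whole circle. That argument fails in higher
order. The identity $G(z) = G(qz) + qzG(q^2z)$ shows only that if one of
$\zeta, q\zeta, q^2\zeta$ is singular then so is another, and the complement
of any sufficiently short arc has this property. Our object is to settle the
general problem: can a solution of \eqref{101} have a wall of singularities
along part of a circle, and continue through another part?

First, we show that it cannot, provided that no quotient $q_i/q_j$ with
$i \neq j$ is a root of unity. A solution that continues through one point of
the circle has at most finitely many singularities there, and they are
algebraic. For linear equations, and for nonlinear equations that can be
solved for an extreme term, it is meromorphic across the whole circle. The
order and degree of the equation and the number of independent multipliers
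are arbitrary, and no small divisor condition is imposed.

Second, we apply this result to the linear equation \eqref{102}. When $q$ and
the coefficients are algebraic, every power series solution is rational or
has a natural boundary. We show that this statement fails, for every $q$, if
arbitrary complex coefficients are allowed. For basic hypergeometric series
we obtain a classification valid for all parameters.

Third, we prove two further results on the uniformity of boundary behavior.
One concerns linear differential-difference equations, and the other is a
zero-one law for nontangential limits.

The method is to replace the given equation by others whose multipliers all
lie in a very short arc. These exist by a count of transcendence degrees.
Such an equation continues a solution past the endpoint of any longer arc on
which the solution is already regular.

Earlier work on series with $|q|=1$ mostly concerns particular functions.
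Hardy and Littlewood \cite{HL46} determined the radius of convergence of
$\sum z^n/(q;q)_n$. Driver, Lubinsky, Petruska and Sarnak \cite{DLPS91} and
Petruska \cite{Pe92} studied $\sum (a;q)_n z^n$, which also satisfies a first
order equation. The natural boundary of the Rogers--Ramanujan function $G$
appears in Lubinsky's work \cite{Lu03} on the Baker--Gammel--Wills conjecture.
Breuer and Simon \cite{BS11} gave general criteria for natural boundaries in
terms of bounded sequences of Taylor coefficients. For general equations with
$|q|=1$, the convergence of formal solutions and the local classification
have been treated by B\'ezivin \cite{Be92}, Di Vizio \cite{DV09}, and Gontsov,
Goryuchkina and Lastra \cite{GGL22}. For linear Mahler equations, the
dichotomy between rational functions and natural boundaries is due to Rand\'e;
see \cite{BCR13}.

We know of no earlier general theorem on natural boundaries for \eqref{101}
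beyond first order. The problem is the common form of the questions studied
in these examples, and we have not seen it stated as a formal conjecture. For
the single base linear equation \eqref{102} our continuation argument becomes
quite short, and we cannot exclude that this case of it has been noticed before.

\section{Summary of results}

Let $C_R$ denote the circle $|z|=R$, where $0<R<\infty$, and let $f$ be
meromorphic on an annulus $R - \delta < |z| < R$. A point $\zeta \in C_R$ is
{\em regular} for $f$ if $f$ continues meromorphically to a neighborhood of
$\zeta$, and is {\em singular} otherwise. Thus poles count as regular points.
The circle is a {\em natural boundary} if all its points are singular. The
{\em radius of meromorphy} of a germ at $0$ is the radius of the largest disk
about $0$ to which it continues meromorphically. We call
$q_1, \dots, q_k \in \CC^*$ {\em nondegenerate} if no quotient $q_i/q_j$ with
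$i \ne j$ is a root of unity.

\begin{theorem}\label{th21}
{\rm (Natural Boundary Theorem)}
Let $f$ be meromorphic near $0$ and satisfy an equation \eqref{101} with
nondegenerate multipliers and with coefficients meromorphic on $\CC$. Suppose
that its radius of meromorphy $R$ is finite.

(1) Either $C_R$ is a natural boundary of $f$, or $f$ has only finitely many
singular points on $C_R$, each of them an algebraic branch point.

(2) If $P$ has total degree one in $Y_1, \dots, Y_k$, then $C_R$ is a natural
boundary of $f$.
\end{theorem}

This follows from two results that involve only a neighborhood of $C_R$. Let
$\TT$ be the group of complex numbers of modulus one. Let $\sK$ be the field
of germs along $C_R$ of functions meromorphic on an annulus
$R-\delta<|z|<R$. Let $\sM$ be its subfield of functions meromorphic on an
annulus $R-\delta<|z|<R+\delta$. For $g \in \TT$ put
$$
f_g(z) := f(gz).
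$$
The map $f \mapsto f_g$ is an automorphism of $\sK$ that preserves $\sM$. We
call $f \in \sK$ {\em difference-algebraic} if $f_{q_1}, \dots, f_{q_k}$ are
algebraically dependent over $\sM$ for some nondegenerate
$q_1, \dots, q_k \in \TT$.

\begin{theorem}\label{th22}
{\rm (Algebraic Equations)}
Let $f \in \sK$ be algebraic over a field generated over $\sM$ by finitely
many difference-algebraic functions. If $f$ has a regular point on $C_R$,
then it has only finitely many singular points on $C_R$, each of them an
algebraic branch point.
\end{theorem}

The generators may have different multipliers. In particular, if series with
different bases are combined algebraically, then their singularities cannot
cancel on one arc and fill another.

We say that $f \in \sK$ satisfies an {\em equation in solved form} if
\begin{equation}\label{201}
f \in \sM(f_{h_1}, \dots, f_{h_l}),
\end{equation}
where $1, h_1, \dots, h_l \in \TT$ are nondegenerate, and no nonempty product
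of the $h_j$, with repetitions allowed, equals $1$. An example is a nonzero
solution of an equation of $q$-Painlev\'e type $f(qz)f(z/q) = F(z, f(z))$,
with $F$ rational and $q \in \TT$ not a root of unity. There $h_1 = q^{-1}$
and $h_2 = q^{-2}$.

\begin{theorem}\label{th23}
{\rm (Equations in Solved Form)}
Let $f \in \sK$ satisfy an equation in solved form, or a linear relation
\begin{equation}\label{202}
a_1 f_{q_1} + \dots + a_k f_{q_k} \in \sM
\end{equation}
with nondegenerate $q_j \in \TT$ and with $a_j \in \sM$ not all zero. Then
either $f \in \sM$ or $C_R$ is a natural boundary of $f$.
\end{theorem}

Theorems \ref{th21}--\ref{th23} are proved in \S4, using the lemmas of \S3.
In \S5 we allow derivatives. Let $\sD := \sM[\vartheta]$ be the ring of
differential operators in $\vartheta := z\frac{d}{dz}$.

\begin{theorem}\label{th24}
{\rm (Differential-Difference Equations)}
Let $f \in \sK$ satisfy $L_1 f_{q_1} + \dots + L_k f_{q_k} \in \sM$, with
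nondegenerate $q_j \in \TT$ and with $L_j \in \sD$ not all zero. Then either
$C_R$ is a natural boundary of $f$, or $f$ continues holomorphically through
all but finitely many points of $C_R$.
\end{theorem}

In the remaining results $q \in \TT$ is not a root of unity. Write
$\sigma f(z) := f(qz)$. After division by a power of $z$, an equation
\eqref{102} having a power series solution takes the form $Lf = b$, where $b$
is a polynomial and
\begin{equation}\label{203}
L = \sum_{i=0}^d z^i \chi_i(\sigma), \qquad
\chi_i \in \CC[x], \quad \chi_0 \neq 0, \quad \chi_d \neq 0.
\end{equation}
We call the equation {\em Diophantine} if there are $c, \tau > 0$ such that
\begin{equation}\label{204}
|q^n - \alpha| \ge c\, n^{-\tau} \quad \text{for all large } n,
\end{equation}
both for $\alpha = 1$ and for every root $\alpha$ of $\chi_0 \chi_d$. In \S6
we prove the following result.

\begin{theorem}\label{th25}
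{\rm (Rationality or Natural Boundary)}

(1) Let $f \in \CC[[z]]$ solve a Diophantine equation \eqref{102}. Then either
$f$ is rational, or $f$ converges near $0$ and continues meromorphically, with
finitely many poles, to a disk of finite radius whose boundary is a natural
boundary.

(2) The equation is Diophantine if $q$ is algebraic and the polynomials $a_j$
have algebraic coefficients. For fixed $a_j \in \CC[z]$ it is Diophantine for
almost every $q \in \TT$.

(3) For every $q$ there is an equation \eqref{102} with a transcendental
entire solution.
\end{theorem}

A {\em basic hypergeometric series} is a series $f = \sum_{n \ge 0} c_n z^n$
with
\begin{equation}\label{205}
c_0 = 1, \qquad c_{n+1} = \rho(q^n)\, c_n,
\end{equation}
where $\rho \in \CC(x)$ has no pole at any $q^n$ with $n \ge 0$. This includes
all series ${}_r\phi_s$. The next result, proved in \S7, has no arithmetic
hypothesis.

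\begin{theorem}\label{th26}
{\rm (Basic Hypergeometric Series)}
Let $f$ be a basic hypergeometric series with radius of convergence
$0<R<\infty$. Then $C_R$ is a natural boundary of $f$, unless
$c_n = \lambda^n S(q^n)$ for all $n \ge 0$, for some $\lambda \in \CC^*$ and
$S \in \CC[x]$. In that case $f$ is rational.
\end{theorem}

Finally, in \S8 we replace arcs by sets of positive measure.

\begin{theorem}\label{th27}
{\rm (Nontangential Limits)}
Let $f \in \sK$, and suppose that $f, f_q, \dots, f_{q^k}$ are algebraically
dependent over $\sM$. Then the set of points of $C_R$ at which $f$ has a
finite nontangential limit has measure zero or has full measure.
\end{theorem}

\paragraph{\bf Notation.}
For $\zeta \in C_R$ we let $\sM_\zeta$ be the field of meromorphic germs at
$\zeta$. We let $\sK_\zeta$ be the field of germs of functions meromorphic on
a set $\{|z - \zeta| < \delta,\ |z| < R\}$. Both $\sK$ and $\sM_\zeta$ are
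subfields of $\sK_\zeta$ containing $\sM$. The point $\zeta$ is regular for
$f$ exactly when $f \in \sM_\zeta$.

\section{Equations with small rotations}

In this section we show that one nondegenerate relation implies relations
whose multipliers lie in arbitrarily short arcs. We need this for two kinds of
dependence, so we use the language of matroids.

Consider a matroid on the set $\TT$, given by a rank function $\rk$ on finite
subsets. We call it {\em invariant} if $\rk(gA) = \rk(A)$ for all $g \in \TT$
and all finite $A$. A finite set $A$ is {\em dependent} if $\rk(A) < |A|$, and
a {\em circuit} is a minimal dependent set. Each element of a circuit lies in
the closure of the other elements. The main example is
\begin{equation}\label{301}
\rk_f(A) := \operatorname{trdeg}_{\sM}\, \sM(f_g : g \in A),
\qquad f \in \sK.
\end{equation}
It is invariant because rotations are automorphisms of $\sK$ preserving $\sM$.

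Let $\Gamma \subset \TT$ be an infinite finitely generated subgroup. Fix a
surjective homomorphism $\pi: \Gamma \to \ZZ^m$, with $m \ge 1$, whose kernel
is the finite group $\Phi$ of roots of unity in $\Gamma$. For integers
$N \ge 0$ put
$$
B_N := \{ g \in \Gamma : \|\pi(g)\|_\infty \le N \},
\qquad \text{so that} \quad |B_N| = |\Phi|\,(2N+1)^m.
$$
The first lemma is a form of the standard count behind dimension polynomials
in difference algebra, cf.\ Levin \cite{Le08}.

\begin{lemma}\label{le31}
Suppose that an invariant matroid has a dependent set
$\{q_1, \dots, q_k\} \subset \Gamma$ which is nondegenerate. Then
$\rk(B_N) = O(N^{m-1})$ as $N \to \infty$.
\end{lemma}

\begin{proof}
Passing to a subset, we may assume that the set is a circuit. The vectors
$\pi(q_j)$ are distinct, by nondegeneracy. Number them so that $\pi(q_1)$ is
lexicographically largest, and put $h_j := q_j/q_1$ for $2 \le j \le k$. Each
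$\pi(h_j)$ is lexicographically negative. By invariance, every $g \in \Gamma$
lies in the closure of $\{gh_2, \dots, gh_k\}$.

Choose an integer $w \ge 0$ with $\|\pi(h_j)\|_\infty \le w$ for all $j$, and
let $N \ge w$. If $g \in B_{N-w}$, then every $gh_j$ lies in $B_N$, and
$\pi(gh_j)$ is lexicographically smaller than $\pi(g)$. By induction along the
lexicographic order on the finite set $\pi(B_N)$, all of $B_N$ lies in the
closure of $B_N \smallsetminus B_{N-w}$. Hence
$$
\rk(B_N) \le |B_N| - |B_{N-w}| = O(N^{m-1}). \qedhere
$$
\end{proof}

\begin{lemma}\label{le32}
Suppose that an invariant matroid satisfies $\rk(B_N) = O(N^{m-1})$. Then for
every $\ep > 0$ there is a finite set $T \subset (0, \ep)$, possibly empty,
such that
\begin{equation}\label{302}
\{1\} \cup \{ e^{-it} : t \in T \}
\end{equation}
is a circuit.
\end{lemma}

\begin{proof}
We may assume $\ep < 1$. Divide $\TT$ into a fixed number $J$ of arcs, each of
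length less than $\ep$. One of them contains at least $|B_N|/J$ elements of
$B_N$. For large $N$ this number exceeds $\rk(B_N)$, so the arc contains a
circuit. Divide that circuit by its last element in the counterclockwise
order of the arc. By invariance the result is a circuit, and it has the form
\eqref{302}.
\end{proof}

We use these circuits through the following observation.

\begin{lemma}\label{le33}
Let $U \subset C_R$ be open. Suppose that for every $\ep > 0$ there is a
finite set $T \subset (0,\ep)$ such that, for all $\zeta \in C_R$,
\begin{equation}\label{303}
e^{-it}\zeta \in U \ \text{ for all } t \in T
\quad \Longrightarrow \quad \zeta \in U.
\end{equation}
Then $U$ is empty or $U = C_R$.
\end{lemma}

\begin{proof}
Otherwise let $\zeta \notin U$ be the counterclockwise endpoint of a component
of $U$. Then $U$ contains $\{e^{-it}\zeta : 0 < t < \ep\}$ for some $\ep > 0$,
and \eqref{303} gives $\zeta \in U$, a contradiction.
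\end{proof}

\section{Analytic continuation along the circle}

In this section we prove Theorems \ref{th21}--\ref{th23}. We call
$\zeta \in C_R$ an {\em algebraic point} of $f \in \sK$ if $f$, viewed in
$\sK_\zeta$, is algebraic over $\sM_\zeta$.

\begin{lemma}\label{le41}
(1) Let $\zeta$ be an algebraic point of $f$. Then all other points of $C_R$
near $\zeta$ are regular, and $\zeta$ is regular or is an algebraic branch
point.

(2) If all points of $C_R$ are regular for $f$, then $f \in \sM$.
\end{lemma}

\begin{proof}
(1) The monic minimal polynomial of $f$ over $\sM_\zeta$ has nonzero
discriminant. On a small punctured disk about $\zeta$ its coefficients are
holomorphic and its discriminant does not vanish. Its roots are therefore
locally holomorphic there, and have convergent Puiseux expansions at $\zeta$
with finitely many negative powers. On the part of the disk inside $C_R$ the
function $f$ is one of these roots.

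(2) Cover $C_R$ by finitely many small disks centered on $C_R$, to each of
which $f$ continues. A nonempty intersection of two of them is convex and
meets $\{|z|<R\}$. Hence the continuations agree on overlaps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th22}]
Let $f$ be algebraic over $\sM(u_1, \dots, u_s)$, with each $u_i$
difference-algebraic. Choose an infinite finitely generated group
$\Gamma \subset \TT$ that contains the multipliers of an equation for each
$u_i$. Every $f_g$ is algebraic over $\sM((u_1)_g, \dots, (u_s)_g)$, so Lemma
\ref{le31} gives
$$
\rk_f(B_N) \le \sum_{i=1}^s \rk_{u_i}(B_N) = O(N^{m-1}).
$$
By Lemma \ref{le32}, for each $\ep>0$ there is a finite set
$T \subset (0,\ep)$ such that
\begin{equation}\label{401}
f \ \text{ is algebraic over } \ \sM\big(f(e^{-it}z) : t \in T\big).
\end{equation}

Let $U$ be the set of algebraic points of $f$. It is open by Lemma
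\ref{le41}(1), and nonempty by hypothesis. Suppose that $e^{-it}\zeta \in U$
for all $t \in T$. Then each function $f(e^{-it}z)$, viewed in $\sK_\zeta$, is
algebraic over $\sM_\zeta$. Since $\sM \subset \sM_\zeta$, it follows from
\eqref{401} that $f$ is algebraic over $\sM_\zeta$. Thus \eqref{303} holds,
and Lemma \ref{le33} gives $U = C_R$. The theorem now follows from Lemma
\ref{le41}(1) and the compactness of $C_R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th23}]
We first put \eqref{202} in solved form. Discard the terms with $a_j = 0$. If
only one term remains then $f \in \sM$. Otherwise let $\Gamma$ be generated by
the $q_j$, and number them so that $\pi(q_1)$ is lexicographically largest.
Replacing $z$ by $z/q_1$ and solving for $f$ gives a relation \eqref{201} with
multipliers $q_j/q_1$, $j \ge 2$. Any nonempty product of these has a
lexicographically negative image under $\pi$, so it is not $1$.

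Now assume \eqref{201}, and suppose that $f$ has a regular point. Since $f$ is
difference-algebraic, Theorem \ref{th22} shows that its set $\Sigma$ of
singular points is finite. If all the points $h_j\zeta$ are regular, then
$f \in \sM_\zeta$ by \eqref{201}, because $\sM_\zeta$ is a field containing
$\sM$. Hence for each $\zeta \in \Sigma$ there is a $j$ with
$h_j \zeta \in \Sigma$. If $\Sigma$ were nonempty, repeating this step would
lead to a cycle, and so to a nonempty product of the $h_j$ equal to $1$.
Therefore $\Sigma$ is empty, and $f \in \sM$ by Lemma \ref{le41}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th21}]
(1) Let $F$ be the field of meromorphic functions on $\CC$. The germs
$f(q_jz)$ at $0$ are algebraically dependent over $F$. Choose a minimal
dependent subfamily, and rescale $z$ so that one of its multipliers of largest
modulus becomes $1$. We obtain nondegenerate $1, h_1, \dots, h_l$, with
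$|h_j| \le 1$, such that $f$ is algebraic over $F(f(h_1z), \dots, f(h_lz))$.
All these functions are meromorphic on $|z|<R$, so the relation holds there,
and hence in $\sK$. The functions $f(h_jz)$ with $|h_j|<1$ belong to $\sM$, as
do the elements of $F$. Thus $f$ is difference-algebraic, and Theorem
\ref{th22} applies.

(2) Discard the terms of the linear equation whose coefficient is zero, and
rescale $z$ so that $\max |q_j| = 1$. The terms with $|q_j|<1$ belong to
$\sM$, so we obtain a relation \eqref{202}. By the definition of $R$ we have
$f \notin \sM$, and Theorem \ref{th23} applies.
\end{proof}

\paragraph{\em Remark.}
The substitution $z \mapsto 1/z$ inverts the multipliers and preserves the
hypotheses of Theorem \ref{th23}. Suppose that an equation in solved form has
coefficients meromorphic on $\CC^*$, and that a solution is meromorphic near
some circle about $0$. Then the solution has a largest annulus of meromorphy,
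and each boundary circle of positive finite radius is a natural boundary.

\section{Differential-difference equations}

In this section we apply the lemmas of \S3 to a second matroid. The ring $\sD$
has a division algorithm, so it is an Ore domain and has a skew field of
fractions $\sQ$. Elements of the left $\sD$-module $\sK/\sM$ are linearly
dependent over $\sD$ exactly when their images in
$\sQ \otimes_{\sD} (\sK/\sM)$ are linearly dependent over $\sQ$. Hence
$\sD$-linear dependence of the classes of the $f_g$ defines a matroid on
$\TT$. It is invariant, since rotations preserve $\sM$ and commute with
$\vartheta$.

\begin{proof}[Proof of Theorem \ref{th24}]
The set $\{q_1, \dots, q_k\}$ is dependent in this matroid. By Lemmas
\ref{le31} and \ref{le32}, for each $\ep>0$ there is a relation
\begin{equation}\label{501}
M_0 f = b + \sum_{t \in T} M_t f_{e^{-it}},
\end{equation}
with $T \subset (0,\ep)$ finite, $b \in \sM$, and $M_0, M_t \in \sD$. We have
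$M_0 \neq 0$ because \eqref{302} is a circuit.

Let $U$ consist of those $\zeta \in C_R$ such that $f$ continues
holomorphically through every point of a punctured neighborhood of $\zeta$ in
$C_R$. This set is open, and it contains every regular point.

Suppose that $e^{-it}\zeta \in U$ for all $t \in T$, and let $\xi \ne \zeta$ be
a point of $C_R$ sufficiently close to $\zeta$. On a small disk $\Delta$ about
$\xi$, the right side of \eqref{501} extends holomorphically, and $M_0$ has
holomorphic coefficients and nonvanishing leading coefficient. By the
existence theorem for linear differential equations, a holomorphic germ of $f$
at a point of $\Delta \cap \{|z|<R\}$ continues to all of $\Delta$. The
continuation agrees with $f$ on this connected intersection. Thus
$\zeta \in U$.

By Lemma \ref{le33}, either $U$ is empty or $U = C_R$. In the first case $C_R$
is a natural boundary. In the second, compactness shows that there are only
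finitely many exceptional points.
\end{proof}

\section{Linear equations and rationality}

In this section we prove Theorem \ref{th25}. In view of Theorem \ref{th21},
the main point is to exclude transcendental solutions that are meromorphic on
$\CC$.

\begin{lemma}\label{le61}
Suppose that \eqref{204} holds for $1$ and for $\alpha$. Then there are $n_0$
and $C$ such that
$$
\prod_{n=n_0}^{N} |q^n - \alpha| \ge e^{-CN}
\quad \text{for all } N \ge n_0.
$$
\end{lemma}

\begin{proof}
Since $q$ is not a root of unity, we may decrease $c$ so that $c<1$ and
$|q^n-1| \ge cn^{-\tau}$ for all $n \ge 1$. Choose $n_0 \ge 1$ so that
\eqref{204} holds for $\alpha$ when $n \ge n_0$. Let $\nu(t)$ count the
integers $n \in [n_0, N]$ with $|q^n - \alpha| < t$. Two such integers $n<n'$
satisfy $|q^{n'-n}-1| < 2t$, and hence $n'-n > (c/2t)^{1/\tau}$. Therefore
$\nu(t) \le 1 + N(2t/c)^{1/\tau}$. Also $\nu(t) = 0$ for $t \le cN^{-\tau}$. It
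follows that
$$
\sum_{n=n_0}^N \log^+ \frac{1}{|q^n - \alpha|}
= \int_{cN^{-\tau}}^1 \nu(t)\, \frac{dt}{t} = O(N). \qedhere
$$
\end{proof}

The convergence assertion in the next lemma is of a known type, cf.\
\cite{Be92}, \cite{DV09}. We include it because both bounds have the same
proof.

\begin{lemma}\label{le62}
Let $L$ be the operator \eqref{203} of a Diophantine equation, and let
$f = \sum c_nz^n$ be a formal power series such that $Lf$ is a polynomial.
Then $f$ is a polynomial, or its radius of convergence is positive and finite.
\end{lemma}

\begin{proof}
For all large $n$ we have
\begin{equation}\label{601}
\sum_{i=0}^d \chi_i(q^{n+d-i})\, c_{n+d-i} = 0,
\qquad \chi_0(q^{n+d})\, \chi_d(q^n) \neq 0.
\end{equation}
If $d=0$, then $f$ is a polynomial. Otherwise put
$v_n := \max(|c_n|, \dots, |c_{n+d-1}|)$ and
$K := \sum_i \max_{\TT}|\chi_i|$. Then \eqref{601} gives, for large $n$,
$$
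\frac{|\chi_d(q^n)|}{K}\, v_n \;\le\; v_{n+1} \;\le\;
\frac{K}{|\chi_0(q^{n+d})|}\, v_n .
$$
If $f$ is not a polynomial, then $v_n > 0$ for all large $n$. Factor $\chi_0$
and $\chi_d$, and apply Lemma \ref{le61} to each linear factor. We obtain a
constant $C'$ with $e^{-C'n} \le v_n \le e^{C'n}$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th25}]
(1) By Lemma \ref{le62} the series converges near $0$. Let $R \le \infty$ be
its radius of meromorphy. Suppose that $f$ has a pole on a circle $C_r$ with
$r<R$. There are only finitely many poles on $C_r$, so there is one, say
$\zeta$, such that no $q^n\zeta$ with $n \ge 1$ is a pole. Equation
\eqref{102} then forces $a_0(\zeta) = 0$. Thus only finitely many circles
carry poles, and $f$ has finitely many poles in $|z|<R$.

If $R<\infty$, then $C_R$ is a natural boundary by Theorem \ref{th21}(2). If
$R = \infty$, let $u$ be the sum of the principal parts of $f$, so that $f-u$
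is entire. The function $L(f-u) = b - Lu$ is both entire and rational, hence
is a polynomial. By Lemma \ref{le62}, $f-u$ is a polynomial, and $f$ is
rational.

(2) The bound \eqref{204} is trivial if $|\alpha| \neq 1$. Baker's theorem on
linear forms in logarithms \cite[Theorem 3.1]{Ba75} implies that, for nonzero
algebraic numbers $q$ and $\alpha$, there is a constant $\tau$ such that
$|q^n\alpha^{-1} - 1| \ge n^{-\tau}$ whenever $n \ge 2$ and $q^n \ne \alpha$.
The equality $q^n = \alpha$ holds for at most one $n$. This proves the first
assertion.

For the second, note that the polynomials $\chi_i$ do not depend on $q$. For
fixed $\alpha$, the set of $q \in \TT$ with $|q^n - \alpha| < n^{-2}$ has
measure $O(n^{-2})$, so the Borel--Cantelli lemma applies.

(3) Put $n_1 = 1$, $n_2 = 2$ and $\eta_0 = 1$. Given $n_1 < \dots < n_{j+1}$,
set
$$
\eta_j := \frac14 \min\Big( \eta_{j-1},\; e^{-jn_{j+1}},\;
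\min_{0 \le n < n_j} |q^n - q^{n_j}| \Big),
$$
and choose $n_{j+2} > n_{j+1}$ with $|q^{n_{j+2}} - q^{n_j}| < \eta_j$. The
numbers $q^{n_j}$ converge to a limit $\beta_1$ along odd $j$, and to a limit
$\beta_2$ along even $j$. Moreover
\begin{equation}\label{602}
|q^{n_j} - \beta_i| < 2\eta_j \quad \text{for } j \equiv i \pmod 2.
\end{equation}
No $\beta_i$ equals a power $q^n$ with $n \ge 0$, because
$|q^{n_j} - q^n| \ge 4\eta_j$ once $n_j>n$. Hence the numbers
$$
c_N := \prod_{n=0}^{N-1} (q^n - \beta_1)(q^n - \beta_2)
$$
are nonzero. For $n_j < N \le n_{j+1}$, \eqref{602} gives
$|c_N| \le 4^N e^{-jn_{j+1}} \le (4e^{-j})^N$. Thus $f = \sum c_Nz^N$ is a
transcendental entire function. It satisfies
$f - z(\sigma - \beta_1)(\sigma - \beta_2)f = 1$.
\end{proof}

\paragraph{\em Remark.}
The observation that very close approximations of a parameter by powers of $q$
can enlarge the radius of convergence is due to Petruska \cite{Pe92}. In (3)
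two parameters are approximated alternately, which removes any condition on
$q$.

\section{Basic hypergeometric series}

In this section we show that a basic hypergeometric series which is
meromorphic across its circle of convergence is rational. We use the fact that
the sequences $n^j\lambda^n$, with $j \ge 0$ and $\lambda \in \CC^*$, are
linearly independent on every range $n \ge n_0$. A finite linear combination
of them is an {\em exponential polynomial}.

\begin{proof}[Proof of Theorem \ref{th26}]
Write $\rho = A/B$ with coprime polynomials $A$ and $B$. Then $B(q^n) \neq 0$
for $n \ge 0$, so every solution of the recurrence
\begin{equation}\label{701}
B(q^n)\, y_{n+1} = A(q^n)\, y_n, \qquad n \ge 0,
\end{equation}
is a multiple of $(c_n)$. The nonzero operator
$L := B(q^{-1}\sigma) - zA(\sigma)$ satisfies $Lf = B(q^{-1})$.

Suppose that $C_R$ is not a natural boundary. By Theorem \ref{th23}, $f$ is
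meromorphic on a larger disk. Let $u = \sum e_nz^n$ be the sum of its
principal parts at the poles on $C_R$. We have $u \neq 0$, since $R$ is the
radius of convergence, and $e_n$ is an exponential polynomial for $n \ge 0$.
The rational function $Lu$ can have finite poles only on $C_R$. But
$Lu = B(q^{-1}) - L(f-u)$ is holomorphic there, so $Lu$ is a polynomial. Thus
$(e_n)$ satisfies \eqref{701} for large $n$. Both sides are exponential
polynomials, so it satisfies \eqref{701} for all $n \ge 0$.

Choose a coset $\lambda q^{\ZZ}$ that occurs among the bases in $e_n$, and let
$n^j$ be the highest power of $n$ that occurs with a base in this coset. For a
suitable representative $\lambda$, the sum of the corresponding terms is
$n^j \lambda^n S(q^n)$, with $S$ a nonzero polynomial. Comparing the terms
$n^j(\lambda q^i)^n$, $i \in \ZZ$, on the two sides of \eqref{701}, we see that
$\lambda^nS(q^n)$ is itself a solution. It is therefore a nonzero multiple of
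$c_n$, and we may rescale $S$ so that $c_n = \lambda^n S(q^n)$.

Finally, if $c_n = \lambda^nS(q^n)$ with $S = \sum s_ix^i$, then
$f = \sum_i s_i/(1-\lambda q^iz)$.
\end{proof}

\paragraph{\em Remark.}
In the exceptional case $\rho(x) = \lambda S(qx)/S(x)$. In particular $\rho$
is then finite and nonzero at $0$ and at $\infty$. The two series \eqref{103}
have $\rho = qx^2$ and $\rho = qx^2/(1-qx)$, so neither is exceptional.

\section{Nontangential limits}

In this section we prove Theorem \ref{th27}. For a single base the relations
with small rotations have a bounded number of terms, and this allows a measure
theoretic substitute for Lemma \ref{le33}. We use the uniqueness theorem of
Luzin and Privalov \cite[Chap. 6]{Po92}: a meromorphic function on a disk with
nontangential limit $0$ on a set of positive measure vanishes identically. It
applies to elements of $\sK$, by mapping annular sectors conformally onto a
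disk.

\begin{proof}[Proof of Theorem \ref{th27}]
We may assume $k \ge 1$. Let $E$ be the set in the theorem. It is measurable,
and we suppose that it has positive measure.

By invariance, each $f_{q^n}$ is algebraic over
$\sM(f_{q^{n-1}}, \dots, f_{q^{n-k}})$. Hence every finite set of powers of $q$
has rank at most $k$ in the matroid \eqref{301}. For any integer $d \ge 1$, the
set $\{1, q^{-d}, \dots, q^{-kd}\}$ therefore contains a circuit. Multiplying
this circuit by a power of $q^d$, we obtain a relation
\begin{equation}\label{801}
A_l f^l + \dots + A_1 f + A_0 = 0, \qquad
A_i \in \sM[f_{q^{-d}}, \dots, f_{q^{-kd}}], \quad A_l \neq 0.
\end{equation}

Put $E_d := \bigcap_{j=1}^k q^{jd}E$. At almost every $\zeta \in E_d$ all the
$A_i$ have finite nontangential limits, and the limit of $A_l$ is nonzero by
the uniqueness theorem. At such a point, \eqref{801} shows that $f$ is bounded
near $\zeta$ in each Stolz angle, and that its cluster values there are roots
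of a nonzero polynomial. The cluster set in an angle is connected, so it is a
single point. Since the angles are nested, $\zeta \in E$.

Thus $E_d \subset E$ up to a null set. It follows that, up to a null set,
$$
q^d E_d \;\subset\; q^dE \cap \bigcap_{j=2}^{k+1} q^{jd}E \;\subset\; E_d .
$$
Rotation by $q^d$ is ergodic, so $E_d$ has measure zero or full measure. By
continuity of rotation in $L^1(C_R)$, the set $E_d$ has positive measure if
$q^d$ is sufficiently close to $1$. For such $d$ it has full measure, and
hence so does $E$.
\end{proof}

\section{Concluding remarks}

Nondegeneracy cannot be omitted from Theorem \ref{th21}. The equation
$f(z) = f(-z)$ is satisfied by $g(z^2)$ for every $g$, including functions
whose singular set is a proper arc. The second alternative in Theorem
\ref{th21}(1) also occurs, even for transcendental solutions. For example, if
$f(z) = \sqrt{1-2z}\;\Theta(z)$, then $f(z)$ and $f(q^2z)$ are both algebraic
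over $\CC(z, \Theta)$, so they are algebraically dependent over $\CC(z)$. This
function has exactly one singular point on its circle of meromorphy
$|z| = \frac12$.

Theorem \ref{th24} does not extend to nonlinear equations. The function
$\sqrt{1 - e^{-w}}$, with $w = (1+z)/(1-z)$, is holomorphic on the unit disk
and satisfies an algebraic differential equation. Its set of singular points on
the unit circle is countably infinite.

Our results do not classify the solutions that are meromorphic on all of
$\CC$, except in the setting of Theorem \ref{th25}(1). For nonlinear equations
with algebraic data these can be transcendental. If $q$ is one of the two
roots of modulus one of the Salem polynomial $x^4 - x^3 - x^2 - x + 1$, then
$f(z) = e^z$ satisfies
$$
f(z)\, f(q^4z) = f(qz)\, f(q^2z)\, f(q^3z).
$$
For linear equations with algebraic data and several independent multipliers
in $\TT$, we do not know whether such solutions must be rational. The method
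of \S6 would require an analogue of Lemma \ref{le61} for products of values of
a linear recurrence sequence. We also do not know whether Theorem \ref{th27}
holds for several independent multipliers.

\end{document}
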